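\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink,capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\prb}[1]{\textup{\textsc{#1}}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\EXP}{\mathsf{EXPTIME}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sss}{\mathsf{start}}
\newcommand{\ttt}{\mathsf{goal}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\gw}{\mathsf{gw}}
\DeclareMathOperator{\dt}{\mathsf{dt}}
\DeclareMathOperator{\wl}{\mathsf{wl}}
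\DeclareMathOperator{\val}{\mathsf{val}}
\DeclareMathOperator{\dec}{\mathsf{dec}}
\DeclareMathOperator{\ev}{\mathsf{ev}}
\DeclareMathOperator{\maj}{\mathsf{maj}}
\DeclareMathOperator{\Sat}{\mathsf{Sat}}
\DeclareMathOperator{\Sol}{\mathsf{Sol}}

\title{PSPACE-hardness of Approximating Resolution Space,\\
Sum-of-Squares Degree, and Weisfeiler--Leman Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
In the \prb{Resolution Clause Space} problem, the input is an unsatisfiable CNF formula and an integer $k$, and the question is whether resolution can refute the formula while keeping at most $k$ clauses in memory. We prove that this problem is $\PSPACE$-complete, and that clause space is $\PSPACE$-hard to approximate within a factor of $N^{1/50}$, where $N$ is the size of the instance. The same factor is $\PSPACE$-hard for resolution width and depth, for the degree of Sum-of-Squares refutations of 3XOR systems, and for the least dimension at which the Weisfeiler--Leman algorithm distinguishes two colored graphs. To our knowledge, none of these quantities was known to be $\PSPACE$-hard to approximate within any constant factor greater than $1$. All five results follow from one reduction from \prb{3SAT Reconfiguration}. It carries the alphabet squaring trick, as used by Hirahara and Ohsaka (2024)~\cite{HO24a} for \prb{Set Cover Reconfiguration}, over to linear equations. Counting labels modulo $2$ turns their gap of $2$ into a polynomial one.
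\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Many algorithms for refutation, optimization, and isomorphism testing come in \emph{hierarchies}, whose $k$th level reasons about $k$ variables at a time. Examples are resolution of width $k$, the Sum-of-Squares (SOS) relaxation of degree $k$, and the $k$-dimensional Weisfeiler--Leman (WL) algorithm. A closely related resource is the \emph{clause space} of resolution \cite{ET01,ABRW02}, the number of clauses that a refutation must keep in memory. This paper studies how hard it is to estimate the level, or the memory, that a given instance requires.

The exact problems are partly understood. Resolution width is $\EXP$-complete \cite{Ber12}. Resolution depth \cite{Cha13} and the clause space of \emph{tree-like} resolution \cite{HU07} are $\PSPACE$-complete. The clause space of general resolution is easily seen to be computable in polynomial space, but whether it is $\PSPACE$-complete has, to our knowledge, remained open. We refer to Nordstr\"om's survey \cite{Nor13} for background on this measure.

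Less is known about approximation. Chan, Lauria, Nordstr\"om, and Vinyals \cite{CLNV15} proved that pebbling prices, and with them resolution depth, are $\PSPACE$-hard to approximate within any \emph{additive} constant. Polynomial factors are $\NP$-hard for resolution width and for the degree of several algebraic proof systems, by the work on automatability in \cite{AM20,dRGNPRS21}. Those reductions rest on the pigeonhole principle, which is easy for SOS. For the WL dimension, the multiplicative hardness results that we know are inherited from treewidth. They give $\NP$-hardness of a factor close to $1$ \cite{Bon25}, and hardness of every constant factor under the Small Set Expansion Hypothesis \cite{WAPL14}. This leaves room for good approximations to be much easier than the exact problems; for example, they might have short certificates. We therefore ask: \emph{Does hardness beyond $\NP$ survive a multiplicative error?}

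\subsection{Our Results}

We show that it survives even a polynomial error. Our first result settles the complexity of clause space.

\begin{theorem}[informal; see \cref{thm:res}]\label{intro:res}
\prb{Resolution Clause Space} is $\PSPACE$-complete. Moreover, the clause space, the width, and the depth needed to refute a 3CNF formula of size $N$ are each $\PSPACE$-hard to approximate within a factor of $N^{1/50}$.
\end{theorem}

The same instances give hardness for the other two hierarchies.

\begin{theorem}[informal; see \cref{thm:sos}]\label{intro:sos}
The least degree of an SOS refutation of an unsatisfiable 3XOR system of size $N$ is $\PSPACE$-hard to approximate within a factor of $N^{1/50}$.
\end{theorem}

\begin{theorem}[informal; see \cref{thm:wl}]\label{intro:wl}
For two non-isomorphic colored graphs on $N$ vertices with color classes of size at most $4$, the least $k$ such that $k$-dimensional WL distinguishes them is $\PSPACE$-hard to approximate within a factor of $N^{1/50}$.
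\end{theorem}

These statements follow from one gap theorem. It involves the \emph{Gaussian width} of a linear system over $\F_2$, which is the least $K$ such that $0=1$ can be derived by adding equations two at a time, with no equation having more than $K$ variables.

\begin{theorem}[informal; see \cref{thm:main}]\label{intro:main}
For an unsatisfiable 3XOR system of size $N$ and an integer $k$, it is $\PSPACE$-hard to tell apart the following cases:
\begin{itemize}
\item \textup{(Completeness)} Under any assignment, a violated equation can be found with at most $k$ adaptive queries to the variables.
\item \textup{(Soundness)} The Gaussian width exceeds $N^{1/49}k$.
\end{itemize}
\end{theorem}

We have not optimized the exponents and do not claim that they are tight. For width, SOS degree, and WL dimension, we do not determine whether approximation is even $\EXP$-hard.

\subsection{Proof Overview}

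Our starting point is the reduction by which Hirahara and Ohsaka \cite{HO24a} proved that \prb{Minmax Set Cover Reconfiguration} is $\PSPACE$-hard to approximate within any constant factor below $2$. They spread a slowly changing proof over the vertices of a constraint graph, one label per vertex, and charge for the number of labels in use. A single change of the proof affects many vertices. They handle this with the \emph{alphabet squaring trick} of \cite{Ohs23,Ohs24}: a label may hold the old and the new value together, so the vertices can be updated one by one without violating a constraint. Their gap stops at $2$, because holding the initial and the final label at every vertex is always feasible.

A linear equation that is modified by adding one axiom at a time also undergoes a reconfiguration, and its cost is the number of variables it contains. We use this analogy in three steps.

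\begin{enumerate}
\item \emph{Squared labels, counted modulo $2$} (\cref{sec:array}). Take an $r\times r$ array. Each cell is labeled by a pair $(x,x')$ of equal or adjacent satisfying assignments of a 3CNF formula. Cells in a row must agree on $x$, and cells in a column on $x'$. We can move the whole array from $x$ to a neighbor $x'$ one line at a time, so violations of these constraints can be given a very high price. A cell may now hold any formal sum of labels over $\F_2$. The two halves of a label lie in the same connected component of the solution graph. Hence the \emph{parity} of the number of assignments in the goal's component is the same in most cells. This parity is preserved however many labels are in use, as long as we can still decode them. This is what removes the barrier at $2$.

\item \emph{Compression of labels} (\cref{sec:code}). There are exponentially many labels, so we represent an assignment by the graph of a low-degree polynomial. Linear constraints on power sums ensure that every sparse table decodes to a formal sum of valid labels. This step takes the place of the probabilistically checkable reconfiguration proofs used in \cite{HO24a}.

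\item \emph{Reduction to 3XOR} (\cref{sec:sparse}). Expanders split the long equations without destroying the gap. In the completeness case, binary search along the exponentially long derivation yields a shallow decision tree.
\end{enumerate}

The tables of the second step are not our invention. They follow, as we recall it, the Reed--Solomon power-sum encoding in OpenAI's proof of polynomial-factor $\NP$-hardness for the nearest codeword and closest vector problems \cite{OAI26b}. We need a decoder that is additive and commutes with changing one variable, so we give a complete proof. Counting labels modulo $2$ goes back to Arora, Babai, Stern, and Sweedyk \cite{ABSS97}, and the expander gadget to Papadimitriou and Yannakakis \cite{PY91}. Our contribution is the squared array with its parity invariant, and the resulting link between reconfiguration and the width of derivations.

\subsection{Related Work}

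$\PSPACE$-hardness of approximation for reconfiguration problems was established independently in \cite{HO24b} and \cite{GKMRW25}. Optimal factors are now known for \prb{Set Cover Reconfiguration} \cite{HO24a} and \prb{$q$-CSP Reconfiguration} \cite{HO26}. Our reduction needs only the hardness of exact reconfiguration \cite{GKMP09}.

Equivalence under $k$-dimensional WL is $\mathsf{P}$-complete for fixed $k$ \cite{Gro99} and $\mathsf{coNP}$-hard when $k$ is part of the input \cite{Sep24,LRS25}. A recent preprint \cite{OAI26a} proves an unconditional $n^{\Omega(k)}$ time lower bound for every sufficiently large fixed $k$. These results, like Berkholz's theorem on width \cite{Ber12}, concern the exact level and do not assert a multiplicative gap.

Gaussian width was introduced by Ben-Sasson and Impagliazzo \cite{BI10}. Its consequences for SOS \cite{Gri01,Sch08} and for WL \cite{CFI92,ABD09} are well known. We repeat the short arguments in \cref{sec:appl}.

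\section{Preliminaries}

\subsection{Notations}

We write $[n]=\{1,\dots,n\}$, and $|z|$ for the Hamming weight of a binary vector $z$. Sets are identified with their indicator vectors over $\F_2$, so $+$ on sets is symmetric difference. We use the convention $0^0=1$. All hardness results are under deterministic polynomial-time many-one reductions to the corresponding gap problem.

\subsection{Linear Systems and Their Refutations}

A \emph{system} $\Phi$ is a finite list of linear equations over $\F_2$, called \emph{axioms}, each containing at least one variable. Its \emph{size} is the number of variables plus the number of axioms. Its \emph{total length} is the number of occurrences of variables. It is a \emph{3XOR system} if each axiom has at most three variables.

A \emph{derivation} is a sequence of equations, each of which is $0=0$, an axiom, or the sum of two earlier ones. Its \emph{width} is the largest number of variables in one of its equations. For unsatisfiable $\Phi$, the \emph{Gaussian width} $\gw(\Phi)$ is the least width of a derivation of $0=1$.

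A \emph{sweep} of length $T$ and width $\kappa$ is a sequence of $T$ axioms, with repetitions allowed, whose sum is $0=1$ and whose partial sums have at most $\kappa$ variables each. Let $\dt(\Phi)$ be the least depth of a decision tree in which the answers leading to any leaf assign all variables of some axiom and violate it.

\begin{observation}\label{obs:search}
If $\Phi$ has a sweep of length $T\ge2$ and width $\kappa$, then $\dt(\Phi)\le\kappa\lceil\log_2T\rceil$.
\end{observation}
\begin{proof}
The empty partial sum is true and the last one is false. Binary search, querying all variables of one partial sum per step, finds a true partial sum followed by a false one. The axiom between them is violated, and its variables have all been queried.
\end{proof}

\subsection{\prb{3SAT Reconfiguration}}

For a 3CNF formula $\varphi$, let $\Sat(\varphi)$ be its set of satisfying assignments. Two of them are \emph{adjacent} if they differ in at most one variable; in particular, each is adjacent to itself.

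\begin{theorem}[Gopalan, Kolaitis, Maneva, and Papadimitriou \cite{GKMP09}]\label{thm:gkmp}
Given $\varphi$ and $x^\sss,x^\ttt\in\Sat(\varphi)$, it is $\PSPACE$-complete to decide whether $x^\sss$ and $x^\ttt$ are connected by a path of adjacent satisfying assignments.
\end{theorem}

Throughout, $\varphi$ has $n\ge2$ variables and $m$ clauses, and every variable occurs in some clause. Unused variables can be deleted without affecting connectivity.

\section{Alphabet Squaring over $\F_2$ and Gaussian Width}

In this section, we prove the following theorem. We encode pairs of assignments in \cref{sec:code}, build a system of long equations in \cref{sec:array}, and convert it into a 3XOR system in \cref{sec:sparse}.

\begin{theorem}\label{thm:main}
Given an unsatisfiable 3XOR system $\Phi$ of size $N$ and an integer $k\ge3$, it is $\PSPACE$-hard to distinguish $\dt(\Phi)\le k$ from $\gw(\Phi)>N^{1/49}k$. This holds even if $N$ is required to exceed any given constant.
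\end{theorem}

\subsection{A Linear Code for the Squared Alphabet}\label{sec:code}

\begin{proposition}\label{prp:code}
Given $\varphi$ and an even integer $h\ge4m+10$, one can construct in time $\operatorname{poly}(n,m,h)$
\begin{itemize}
\item integers $\ell=O(n^2h^4)$ and $B=O(n^5mh^8)$, and a space $\calT=\F_2^{B_0}$ with $2B_0\le B$,
\item a linear code $\calC\subseteq\F_2^B$, given by a parity-check matrix $H$ with at most $B$ rows, and
\item linear maps $\pi_1,\pi_2\colon\F_2^B\to\calT$,
\end{itemize}
with the following properties, where $W=h\ell/2$.
\begin{enumerate}
\item[\textup{(a)}] There are polynomial-time computable encodings $\Gamma(x)\in\calT$ of each $x\in\Sat(\varphi)$ and $E(x,x')\in\calC$ of each adjacent pair, such that
\[
|E(x,x')|\le(2m+1)\ell,\qquad \pi_1E(x,x')=\Gamma(x),\qquad \pi_2E(x,x')=\Gamma(x').
\]
\item[\textup{(b)}] Let $\chi\colon\Sat(\varphi)\to\F_2$ take equal values on adjacent assignments. Then there are a set $\calL\subseteq\calT$, containing $0$ and every $\Gamma(x)$, and a function $\val\colon\calL\to\F_2$ such that:
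\begin{enumerate}
\item[\textup{(b1)}] $\val(0)=0$ and $\val(\Gamma(x))=\chi(x)$;
\item[\textup{(b2)}] $\val(Z+Z')=\val(Z)+\val(Z')$ whenever $Z,Z',Z+Z'\in\calL$;
\item[\textup{(b3)}] if $z\in\calC$ and $|z|\le W$, then $\pi_1z,\pi_2z\in\calL$ and $\val(\pi_1z)=\val(\pi_2z)$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\paragraph{Code Description.}
Let $J=nh^2$. Let $\F$ be the field of order $q$, where $q$ is the least power of $2$ with $q\ge5n^2h^4$. Fix distinct $c_1,\dots,c_n\in\F$, and put
\[
P=\F\setminus\{c_1,\dots,c_n\},\qquad \ell=|P|\ge4n^2h^4 .
\]
Let $L_1,\dots,L_n\in\F[X]$ be the Lagrange polynomials of degree less than $n$, so that $L_i(c_l)$ is $1$ if $i=l$ and $0$ otherwise. Put $L_0=0$. For $x\in\F_2^n$, let $f_x=\sum_ix_iL_i$. Let $e_i\in\F_2^n$ be the $i$th unit vector, and put $e_0=0$.

A \emph{table} is a subset $Z\subseteq P\times\F$, and $\calT$ is the space of all tables. The \emph{fiber} of $Z$ at $p\in P$ is $Z_p=\{w\mid(p,w)\in Z\}$. We call $Z$ \emph{regular} if for every $0\le j\le J$ there is $M_j\in\F[X]$ of degree at most $nj$ such that
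\[
\sum_{w\in Z_p}w^j=M_j(p)\quad\text{for all }p\in P.
\]
These \emph{moment polynomials} are unique because $nJ<\ell$. Regularity is an $\F_2$-linear condition. The graph $\{(p,f(p))\mid p\in P\}$ of a polynomial $f$ of degree at most $n$ is regular, with $M_j=f^j$. Define $\Gamma(x)$ as the graph of $f_x$.

For $g\in\F[X]$ of degree at most $n$ and $d\in\{1,X+c_1,\dots,X+c_n\}$, let
\[
T_{g,d}(Z)=\Bigl\{\Bigl(p,\frac{w+g(p)}{d(p)}\Bigr)\Bigm|(p,w)\in Z\Bigr\}.
\]
This map permutes coordinates, so it is linear and preserves weight.

For $0\le i\le n$, let $\varphi_i$ be the formula $\varphi(x)\wedge\varphi(x+e_i)$, which has at most $2m$ clauses. A \emph{local view} of a clause $C$ is an assignment $\beta$ to the variables of $C$ that satisfies it. A word $z\in\F_2^B$ consists of a table $Z^i$ for every $0\le i\le n$, and a table $Z^{i,C,\beta}$ for every clause $C$ of $\varphi_i$ and every local view $\beta$ of $C$. There are between $n+1$ and $(n+1)(16m+1)$ tables, of $B_0=\ell q$ bits each. The word belongs to $\calC$ if
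\begin{enumerate}
\item[(C1)] all of its tables are regular;
\item[(C2)] $Z^i=\sum_\beta Z^{i,C,\beta}$ for every $i$ and every clause $C$ of $\varphi_i$;
\item[(C3)] $T_{\beta_l,X+c_l}(Z^{i,C,\beta})$ is regular for all $i,C,\beta$ and every variable $x_l$ of $C$.
\end{enumerate}
These conditions are linear, and Gaussian elimination yields $H$. Finally, define
\[
\pi_1z=\sum_{i=0}^nZ^i,\qquad \pi_2z=\sum_{i=0}^nT_{L_i,1}(Z^i).
\]

\paragraph{Correctness.}
Call a table \emph{light} if it has at most $W=h\ell/2$ elements, and let $\calL$ be the set of light regular tables. Let $\Omega$ be an algebraic closure of $\F(X)$, and let $\calO\subseteq\Omega$ be the ring of elements integral over $\F[X]$. The proof rests on the following lemma, which we prove at the end of this subsection.

\begin{lemma}\label{lem:roots}
For every $Z\in\calL$, there is a set $R(Z)\subseteq\calO$ of at most $h$ elements such that $M_j=\sum_{\alpha\in R(Z)}\alpha^j$ for all $0\le j\le J$.
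\end{lemma}

By invertibility of Vandermonde matrices, a subset of $\Omega$ with at most $J$ elements is empty if its power sums of orders $0,\dots,J$ all vanish. Since the characteristic is $2$, the power sums of a symmetric difference are the sums of the power sums. Consequently $R(Z)$ is unique, even among subsets of $\Omega$ with at most $h$ elements, and
\begin{equation}\label{eq:add}
Z_1+\dots+Z_t=0\ \Longrightarrow\ R(Z_1)+\dots+R(Z_t)=\emptyset
\qquad(Z_1,\dots,Z_t\in\calL,\ t\le nh).
\end{equation}

\begin{claim}\label{clm:relabel}
Let $Z\in\calL$ and $Z'=T_{g,d}(Z)$. If $d=1$, then $Z'$ is regular. Whenever $Z'$ is regular,
$R(Z')=\{(\alpha+g)/d\mid\alpha\in R(Z)\}$.
\end{claim}
\begin{proof}
For $p\in P$ and $j\le J$, the binomial theorem gives
\[
d(p)^j\sum_{w\in Z'_p}w^j=Q_j(p),\qquad\text{where}\quad
Q_j=\sum_{t=0}^j\binom jt g^{j-t}M_t=\sum_{\alpha\in R(Z)}(\alpha+g)^j .
\]
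As $\deg Q_j\le nj$, the first statement follows. Suppose $Z'$ is regular, with moment polynomials $M'_j$. Then $d^jM'_j$ and $Q_j$ agree on $P$ and have degree at most $(n+1)J<\ell$, so they are equal. Uniqueness of $R(Z')$ gives the second statement.
\end{proof}

\begin{proof}[Proof of \cref{prp:code}]
(a) Write $x'=x+e_i$. Put $\Gamma(x)$ into $Z^i$, and into $Z^{i,C,x|_C}$ for each clause $C$ of $\varphi_i$. Leave all other tables empty. Conditions (C1) and (C2) are clear. Condition (C3) holds because $(f_x+x_l)/(X+c_l)$ is a polynomial. The weight is at most $(2m+1)\ell$, and the projections are as required because $f_{x'}=f_x+L_i$.

(b) Let $\overline\F$ be an algebraic closure of $\F$. Since $\calO$ is integral over $\F[X]$, evaluation at $c_l$ extends to a ring homomorphism $\ev_l\colon\calO\to\overline\F$. Fix one such extension for each $l\in[n]$, and put $\dec(\alpha)=(\ev_1(\alpha),\dots,\ev_n(\alpha))$. Extend $\chi$ by zero to all of $\overline\F^{\,n}$, and define
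\[
\val(Z)=\sum_{\alpha\in R(Z)}\chi(\dec(\alpha)).
\]
We have $R(0)=\emptyset$, $R(\Gamma(x))=\{f_x\}$, and $\dec(f_x)=x$, which gives (b1). Property (b2) follows from \cref{eq:add}.

For (b3), let $z\in\calC$ have weight at most $W$. All tables of $z$ lie in $\calL$, as do the tables in (C3). Fix $i$ and $\alpha\in R(Z^i)$, and let $C$ be a clause of $\varphi_i$. By (C2) and \cref{eq:add}, $\alpha\in R(Z^{i,C,\beta})$ for some local view $\beta$. For each variable $x_l$ of $C$, condition (C3) and \cref{clm:relabel} show that $(\alpha+\beta_l)/(X+c_l)\in\calO$. Hence $\alpha\in\beta_l+(X+c_l)\calO$, and so $\ev_l(\alpha)=\beta_l$. Every variable occurs in a clause, so $\dec(\alpha)$ is a Boolean vector satisfying $\varphi_i$. Therefore $\dec(\alpha)$ and $\dec(\alpha+L_i)=\dec(\alpha)+e_i$ are adjacent members of $\Sat(\varphi)$, and $\chi$ agrees on them. By \cref{clm:relabel},
\[
\val(Z^i)=\val\bigl(T_{L_i,1}(Z^i)\bigr).
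\]
The tables $\pi_1z$ and $\pi_2z$ are regular and have weight at most $|z|$, so they lie in $\calL$. Summing the last identity over $i$ and using \cref{eq:add} with $t=n+2$ gives (b3).
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of \cref{lem:roots}]
Since $Z$ is light, the set $P'=\{p\in P\mid |Z_p|\le h\}$ has at least $\ell/2$ elements. Let $s=\max_{p\in P'}|Z_p|$. If $s=0$, each $M_j$ has more than $nJ$ zeros and so vanishes, and we take $R(Z)=\emptyset$. Assume $s\ge1$.

\emph{Step 1: most fibers are the root sets of one polynomial.}
Let
\[
\Delta(X)=\det(M_{i+j})_{0\le i,j<s},\qquad
G(X,Y)=\det\begin{pmatrix}
M_0&M_1&\cdots&M_s\\
\vdots&\vdots&&\vdots\\
M_{s-1}&M_s&\cdots&M_{2s-1}\\
1&Y&\cdots&Y^s
\end{pmatrix}.
\]
Then $\deg\Delta\le nh(h-1)$ and $\deg_XG\le nh^2$, and the coefficient of $Y^s$ in $G$ is $\Delta$. At a point $p$, the matrix defining $\Delta$ equals $VV^{\top}$, where $V=(w^i)_{0\le i<s,\,w\in Z_p}$. So $\Delta(p)\ne0$ if $|Z_p|=s$, and $\Delta(p)=0$ if $|Z_p|<s$. In particular $\Delta\neq0$, and the set $P''=\{p\in P\mid|Z_p|=s\}$ satisfies
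\[
|P''|\ge\ell/2-nh^2>n^2h^4 .
\]
For $p\in P''$ and $w\in Z_p$, all $s+1$ rows of the matrix defining $G(p,w)$ lie in the span of the $s$ vectors $(1,w',\dots,w'^s)$ with $w'\in Z_p$. Hence $G(p,w)=0$, and
\begin{equation}\label{eq:split}
G(p,Y)=\Delta(p)\prod_{w\in Z_p}(Y-w)\qquad(p\in P'').
\end{equation}

\emph{Step 2: the roots have the right power sums.}
Let $\alpha_1,\dots,\alpha_s\in\Omega$ be the roots of $G$ as a polynomial in $Y$, with multiplicity, and let $S_j=\sum_t\alpha_t^j$. By Newton's identities, $S_j$ is an integer polynomial of degree at most $j$ in the coefficients of $G/\Delta$. Thus $\Delta^jS_j$ is a polynomial in $X$ of degree at most $jnh^2$. By \cref{eq:split}, it agrees on $P''$ with $\Delta^jM_j$, whose degree is also at most $jnh^2$. For $j\le J$ this bound is at most $n^2h^4<|P''|$, so $S_j=M_j$. It follows that $\Delta=\prod_{t<t'}(\alpha_t-\alpha_{t'})^2$, so the roots are distinct.

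\emph{Step 3: the roots are integral.}
Let $\rho_j=(M_j,\dots,M_{j+s-1})\in\F[X]^s$, and let $\Lambda_t$ be the $\F[X]$-module spanned by $\rho_0,\dots,\rho_t$. The quotient $\F[X]^s/\Lambda_{s-1}$ has dimension $\deg\Delta$ over $\F$. Hence $\Lambda_{t+1}=\Lambda_t$ for some $t$ with $s-1\le t\le s-1+\deg\Delta$. The moments involved have index at most $2s-1+nh(h-1)\le J$, so they are defined. Write $\rho_{t+1}=\sum_{j\le t}b_j\rho_j$ with $b_j\in\F[X]$, and put $Q(Y)=Y^{t+1}-\sum_{j\le t}b_jY^j$. By Step 2,
\[
\sum_{u=1}^s\alpha_u^i\,Q(\alpha_u)=0\qquad(0\le i<s).
\]
The $\alpha_u$ are distinct, so $Q(\alpha_u)=0$ for every $u$. Since $Q$ is monic, $R(Z)=\{\alpha_1,\dots,\alpha_s\}$ lies in $\calO$.
\end{proof}

\subsection{From \prb{3SAT Reconfiguration} to Linear Systems}\label{sec:array}

\paragraph{Reduction.}
Let $(\varphi,x^\sss,x^\ttt)$ be an instance of \prb{3SAT Reconfiguration}. Apply \cref{prp:code} with a parameter $h$ to be fixed later, and set
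\[
k_0=(2m+1)\ell\le W,\qquad r=3BW .
\]
A \emph{state} $\sigma$ consists of a word $z_{ab}\in\F_2^B$ for each \emph{cell} $(a,b)\in[r]^2$, a table $u_a\in\calT$ for each row $a$, and a table $v_b\in\calT$ for each column $b$. States form a vector space $\F_2^D$ with $D\le2r^2B$. The \emph{syndrome} of the cell $(a,b)$ is
\[
\bigl(Hz_{ab},\ \ \pi_1z_{ab}+u_a,\ \ \pi_2z_{ab}+v_b\bigr),
\]
which has at most $2B$ bits. The \emph{block} of the cell consists of $z_{ab}$ followed by $W$ copies of its syndrome, so it has at most $r$ bits. Let $A\sigma$ be the concatenation of all $r^2$ blocks. The map $A$ is linear and injective. For $x\in\Sat(\varphi)$, let $\sigma^x$ be the state with $z_{ab}=E(x,x)$ and $u_a=v_b=\Gamma(x)$ for all $a,b$. All of its syndromes vanish.

Introduce one variable for each coordinate of $A\sigma$, and write $\langle\sigma\rangle$ for the sum of the variables in the support of $A\sigma$. The system $\Psi$ has the axioms
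\begin{equation}\label{eq:axioms}
\langle\varepsilon\rangle=0\ \text{ for each unit vector }\varepsilon\in\F_2^D,\qquad
\langle\sigma^{x^\sss}\rangle=0,\qquad
\langle\sigma^{x^\ttt}\rangle=1 .
\end{equation}
It is always unsatisfiable, since $\sigma^{x^\ttt}$ is a sum of unit vectors. Each of the $r^2B$ cell coordinates affects one block, and each of the at most $rB$ row and column coordinates affects $r$ blocks. The last two axioms have at most $r^3$ variables each. So $\Psi$ has total length at most $4r^3B$.

\paragraph{Correctness.}
We begin with completeness, where the squared labels are used.

\begin{lemma}[Completeness]\label{lem:complete}
If $x^\sss$ and $x^\ttt$ are connected, then $\Psi$ has a sweep of width at most $r^2(k_0+1)$ and length at most $2^{n+2}D$.
\end{lemma}
\begin{proof}
Take a path of fewer than $2^n$ steps from $x^\sss$ to $x^\ttt$. For each step from $x$ to $x'$, apply the following procedure, flipping one coordinate of the state at a time.
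\begin{framed}
\noindent\textbf{Transformation of $\sigma^x$ into $\sigma^{x'}$.}
\begin{enumerate}
\item For $b=1,\dots,r$: change $v_b$ to $\Gamma(x')$, and every word in column $b$ to $E(x,x')$.
\item For $a=1,\dots,r$: change $u_a$ to $\Gamma(x')$, and every word in row $a$ to $E(x',x')$.
\end{enumerate}
\end{framed}
\noindent
Each coordinate is flipped at most twice per step. By \cref{prp:code}(a), every cell outside the row or column being changed has zero syndrome and a word of weight at most $k_0$. The other $r$ blocks contribute at most $r^2$. So $|A\sigma|\le r^2(k_0+1)$ throughout. The sweep starts with $\langle\sigma^{x^\sss}\rangle=0$, adds the axiom $\langle\varepsilon\rangle=0$ for each flip, and ends by adding $\langle\sigma^{x^\ttt}\rangle=1$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $x^\sss$ and $x^\ttt$ are not connected, then $\gw(\Psi)>r^2W/7$.
\end{lemma}
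\begin{proof}
Let $\chi$ be the indicator of the connected component of $x^\ttt$, and let $\val$ be given by \cref{prp:code}(b). Call a cell $(a,b)$ \emph{good} in a state if its syndrome is zero and $|z_{ab}|\le W$. By (b3), a good cell has $u_a,v_b\in\calL$ and $\val(u_a)=\val(v_b)$. We call this bit the \emph{value} of the cell. Call a state $\sigma$ \emph{low} if $|A\sigma|\le r^2W/7$.

\begin{claim}\label{clm:majority}
For every low state $\sigma$, there is a unique bit $I(\sigma)$ such that at least $5r^2/7$ cells are good and have value $I(\sigma)$. If $\sigma$, $\sigma'$, and $\sigma+\sigma'$ are low, then $I(\sigma+\sigma')=I(\sigma)+I(\sigma')$.
\end{claim}

Assume the claim, and consider a derivation from $\Psi$ of width at most $r^2W/7$. Each of its equations has the form $\langle\sigma\rangle=\lambda$ for a unique state $\sigma$, and this state is low. We show by induction that $\lambda=I(\sigma)$.

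If $\sigma$ is zero or a unit vector, then all but at most $r$ cells have $z_{ab}=0$ and $u_a=v_b=0$. These cells are good with value $0$, so $I(\sigma)=0$. In $\sigma^x$, every cell is good with value $\chi(x)$ by (b1). Since $\chi(x^\sss)=0$ and $\chi(x^\ttt)=1$, the statement holds for all axioms in \cref{eq:axioms}. It passes to sums by \cref{clm:majority}. The equation $0=1$ has $\sigma=0$ and $\lambda=1\ne I(0)$, so it does not occur in the derivation.
\end{proof}

\begin{proof}[Proof of \cref{clm:majority}]
A cell that is not good contributes at least $W$ to $|A\sigma|$. So there are at most $r^2/7$ such cells, and some row $a$ has at least $6r/7$ good cells. If $(a,b)$ is good, then $\val(v_b)=\val(u_a)$, so every good cell of column $b$ has value $\val(u_a)$. These columns contain at least $6r^2/7-r^2/7$ good cells. This proves existence, and uniqueness holds because $5/7>1/2$.

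For additivity, note that three sets of cells of density at least $5/7$ have a common element. So some cell $(a,b)$ is good in $\sigma$, $\sigma'$, and $\sigma+\sigma'$, and its values there are $I(\sigma)$, $I(\sigma')$, and $I(\sigma+\sigma')$. Apply (b2) to the three tables of row $a$.
\end{proof}

\subsection{Reducing Linear Systems to 3XOR}\label{sec:sparse}

Cutting a long equation into a chain would destroy the gap, because one auxiliary variable could then stand for an entire heavy syndrome. We use expanders first. There is a constant $d_0$ such that, for every $t\ge1$, one can construct in polynomial time a loopless multigraph on $t$ vertices of maximum degree at most $d_0$ in which every set $S$ of at most $t/2$ vertices has at least $|S|$ outgoing edges (see, e.g., \cite{PY91}).

\begin{proposition}\label{prp:sparse}
Given an unsatisfiable system $\Psi$ of total length $\Lambda$, one can construct in polynomial time an unsatisfiable 3XOR system $\Phi$ of size $\Theta(\Lambda)$ such that
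\begin{itemize}
\item if $\Psi$ has a sweep of width $\kappa$ and length $T$, then $\Phi$ has a sweep of width $O(\kappa)$ and length $O(T\Lambda)$;
\item $\gw(\Psi)\le5(d_0+1)\gw(\Phi)$.
\end{itemize}
\end{proposition}
\begin{proof}
For each axiom $y_1+\dots+y_t=\lambda$ of $\Psi$, take the above multigraph on $[t]$, called the \emph{gadget} of the axiom, and introduce a new variable for each edge. For each vertex $j$, write the equation whose left side is $y_j$ plus the variables of the edges at $j$. Its right side is $\lambda$ for $j=1$ and $0$ otherwise. Call the resulting system $\Psi'$.

Next, replace each equation $w_1+\dots+w_t=\lambda$ of $\Psi'$ with $t>3$ by the chain
\[
\xi_2=w_1+w_2,\qquad \xi_j=\xi_{j-1}+w_j\ \ (3\le j<t),\qquad \xi_{t-1}+w_t=\lambda,
\]
where the $\xi_j$ are new variables. This gives $\Phi$, from which we discard unused variables.

An axiom of $\Psi$ with $t$ variables is the sum of the $O(t)$ axioms of $\Phi$ that replace it, and these involve $O(t)$ variables in total. So $\Phi$ is unsatisfiable. Every axiom in a sweep of width $\kappa$ has at most $2\kappa$ variables. Replacing it by the corresponding axioms of $\Phi$ proves the first item.

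For the second item, substitute $w_1+\dots+w_j$ for $\xi_j$. This turns each axiom of $\Phi$ into $0=0$ or an axiom of $\Psi'$, so $\gw(\Psi')\le(d_0+1)\gw(\Phi)$. It remains to show that $\gw(\Psi)\le5\gw(\Psi')$.

Take a derivation of $0=1$ from $\Psi'$ of width $K$. To each of its equations attach the set $\tau$ of gadget vertices whose axioms it uses an odd number of times. Let $\maj(\tau)$ be the set of axioms of $\Psi$ whose gadget has more than half of its vertices in $\tau$, and let $e(\tau)$ be the sum of these axioms. Call a vertex \emph{deviant} for $\tau$ if its membership in $\tau$ differs from the membership of its axiom in $\maj(\tau)$.

At most half of each gadget is deviant. The edges leaving the deviant vertices are exactly those whose variables occur in the equation. By expansion, the number of deviant vertices is at most the number of edge variables in the equation, and hence at most $K$. Every variable of $e(\tau)$ either occurs in the equation or belongs to a deviant vertex. Thus $e(\tau)$ has at most $K$ variables.

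We show by induction that $e(\tau)$ has a derivation from $\Psi$ of width at most $5K$. If $|\tau|\le1$, then $e(\tau)$ is $0=0$ or an axiom with one variable. Suppose $\tau_3=\tau_1+\tau_2$, and let $U=\maj(\tau_1)+\maj(\tau_2)+\maj(\tau_3)$. Every vertex in the gadget of an axiom in $U$ is deviant for at least one of $\tau_1,\tau_2,\tau_3$. So the axioms in $U$ have total length at most $3K$. Adding them one at a time to $e(\tau_1)+e(\tau_2)$ derives $e(\tau_3)$ within width $5K$.

Finally, the equation $0=1$ contains no edge variable. Its set $\tau$ therefore has no deviant vertex, and $e(\tau)$ is $0=1$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
We reduce from the problem in \cref{thm:gkmp}. Put $\nu=\max\{n,m\}$. We may assume that $\nu$ exceeds any given constant, by repeating clauses. Construct $\Psi$ with $h=2\nu^{70}$, and apply \cref{prp:sparse} to obtain $\Phi$. We have $B=O(\nu^6h^8)$, $W=O(\nu^2h^5)$, and $r=O(\nu^8h^{13})$. So the size $N$ of $\Phi$ tends to infinity with $\nu$ and satisfies
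\[
N=O(r^3B)=O(\nu^{30}h^{47})=O(\nu^{3320}).
\]
The reduction runs in polynomial time.

If $x^\sss$ and $x^\ttt$ are connected, then by \cref{lem:complete,prp:sparse}, $\Phi$ has a sweep of width $O(\nu r^2\ell)$ and length $2^{O(\nu)}$. By \cref{obs:search}, $\dt(\Phi)\le k$, where $k=c\,\nu^2r^2\ell$ for an absolute integer constant $c$.

If they are not connected, then by \cref{lem:sound,prp:sparse},
\[
\gw(\Phi)=\Omega(r^2h\ell)=\Omega(\nu^{68}k).
\]
Since $3320/49<68$, this exceeds $N^{1/49}k$ for large $\nu$.
\end{proof}

\section{Applications}\label{sec:appl}

We now bound each measure above in terms of $\dt$ and below in terms of $\gw$. Throughout this section, $(\Phi,k)$ is an instance from \cref{thm:main} of sufficiently large size $N$, and $K=\lfloor N^{1/49}k\rfloor$. It suffices to show that the measure is $O(k)$ in the completeness case and $\Omega(K)$ in the soundness case, on an instance of size $O(N)$. The constants are absorbed in passing from the exponent $1/49$ to $1/50$.

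In the soundness case, let $\calD$ be the set of equations that have a derivation of width at most $K$. It contains all axioms and does not contain $0=1$. For a set $U$ of at most $K$ variables, let $\Sol(U)$ be the set of assignments to $U$ satisfying every equation of $\calD$ whose variables lie in $U$.

\begin{lemma}\label{lem:sol}
Suppose $\gw(\Phi)>K$. If $U\subseteq V$ and $|V|\le K$, then $\Sol(V)$ is nonempty and its projection to $U$ is $\Sol(U)$.
\end{lemma}
\begin{proof}
The equations of $\calD$ over $V$ are closed under addition and exclude $0=1$. So $\Sol(V)$ is a nonempty affine space, and they are exactly the equations that hold on it. The equations that hold on its projection to $U$ are therefore exactly those of $\calD$ over $U$.
\end{proof}

\subsection{$\PSPACE$-hardness of Approximation for Resolution}

A \emph{resolution refutation} of a CNF formula derives the empty clause by repeatedly inferring $C\vee C'$ from $C\vee y$ and $C'\vee\neg y$. Its \emph{width} is the largest number of literals in a clause, and its \emph{depth} is the length of a longest chain of inferences. For \emph{clause space}, the refutation is presented as a sequence of memory states, starting from the empty one. Each step loads a clause of the formula, adds a resolvent of two stored clauses, or erases a clause. The clause space is the largest number of clauses stored at once. For a formula, each measure is minimized over all refutations. The \emph{size} of a formula is its number of variables plus its number of clauses.

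We use two known facts. A formula of depth $d$ has width at most $d$ and clause space at most $d+2$ \cite{ET01}. A 3CNF formula of width $w$ has clause space at least $w-3$ \cite{AD08}.

\begin{theorem}\label{thm:res}
For unsatisfiable 3CNF formulas of size $N$, each of clause space, width, and depth is $\PSPACE$-hard to approximate within a factor of $N^{1/50}$. In particular, \prb{Resolution Clause Space} is $\PSPACE$-complete.
\end{theorem}
\begin{proof}
Replace each axiom of $\Phi$ by the at most four clauses that exclude its violating assignments. A decision tree for $\Phi$, read from the leaves to the root, gives a resolution refutation of no greater depth. So in the completeness case all three measures are at most $k+2$.

In the soundness case, suppose some refutation has width at most $K-1$. We walk from the empty clause toward the initial clauses. At a clause with variable set $U$, we keep an element of $\Sol(U)$ that falsifies it. At an inference, \cref{lem:sol} lets us extend this element to the resolved variable. The extension falsifies one premise, and we restrict it to the variables of that premise. We end with an element of $\Sol(U)$ that violates an axiom over $U$, a contradiction. Thus the width and the depth are at least $K$, and the clause space is at least $K-3$.

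For membership in $\PSPACE$, note that the clause space of an unsatisfiable formula is at most its number of variables plus two. We can therefore guess a refutation one memory state at a time in polynomial space, and apply Savitch's theorem.
\end{proof}

\subsection{$\PSPACE$-hardness of Approximation for Sum-of-Squares Degree}

Represent each variable $y$ by a real indeterminate $X_y$ standing for $(-1)^y$, and write $X_S=\prod_{y\in S}X_y$. An equation $\sum_{y\in S}y=\lambda$ is denoted by $(S,\lambda)$. An \emph{SOS refutation} of degree $d$ is a polynomial identity
\[
-1=\sum_ig_i^2+\sum_{(S,\lambda)\in\Phi}g_{S,\lambda}\cdot\bigl(X_S-(-1)^\lambda\bigr)+\sum_yg_y\cdot(X_y^2-1)
\]
over the reals in which every summand has degree at most $d$.

\begin{theorem}\label{thm:sos}
For unsatisfiable 3XOR systems of size $N$, the least degree of an SOS refutation is $\PSPACE$-hard to approximate within a factor of $N^{1/50}$.
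\end{theorem}
\begin{proof}
In the completeness case, take a decision tree of depth at most $k$. The indicator $p$ of a leaf is a product of at most $k$ factors $(1\pm X_y)/2$, and these indicators sum to $1$. If the leaf violates $(S,\lambda)$, then
\[
p\equiv-\tfrac12(-1)^\lambda\,p\cdot\bigl(X_S-(-1)^\lambda\bigr)
\]
modulo the polynomials $X_y^2-1$. Summing over the leaves and negating gives a refutation of degree at most $k+3$.

In the soundness case, we follow \cite{Gri01,Sch08}. Define a linear functional $\widetilde{\mathbb E}$ on polynomials of degree at most $K$ as follows. First reduce modulo the $X_y^2-1$. Then set $\widetilde{\mathbb E}[X_U]=(-1)^\lambda$ if $(U,\lambda)\in\calD$, and $\widetilde{\mathbb E}[X_U]=0$ if there is no such $\lambda$. This is well defined because $0=1$ is not in $\calD$, and $\widetilde{\mathbb E}[1]=1$.

For an axiom $(S,\lambda)$ and $|U|\le K-|S|$, we have $(U,\mu)\in\calD$ if and only if $(U+S,\mu+\lambda)\in\calD$. So $\widetilde{\mathbb E}$ vanishes on the multiples of axioms in a refutation of degree $K$.

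For sets of size at most $K/2$, write $U\sim V$ if $\widetilde{\mathbb E}[X_{U+V}]\ne0$. Closure of $\calD$ under sums with at most $K$ variables makes this an equivalence relation. Choose a representative $U_0$ of each class, and put $s_U=\widetilde{\mathbb E}[X_{U+U_0}]$ for $U\sim U_0$. Then $\widetilde{\mathbb E}[X_UX_V]=s_Us_V$ whenever $U\sim V$. Hence, for $g=\sum_U\hat g_UX_U$ of degree at most $K/2$,
\[
\widetilde{\mathbb E}[g^2]=\sum_{U_0}\Bigl(\sum_{U\sim U_0}s_U\hat g_U\Bigr)^2\ge0 .
\]
Applying $\widetilde{\mathbb E}$ to a refutation of degree at most $K$ would give $-1\ge0$.
\end{proof}

\subsection{$\PSPACE$-hardness of Approximation for Weisfeiler--Leman Dimension}

We use the \emph{bijective pebble game} on two colored graphs $G_0,G_1$ of equal order, played with $p$ pairs of pebbles. In each round, Spoiler lifts a pair, Duplicator chooses a bijection $f\colon V(G_0)\to V(G_1)$, and Spoiler places the pair on some $v$ and $f(v)$. Spoiler wins once the pebbled vertices fail to define a color-preserving partial isomorphism. For $k\ge2$, the $k$-dimensional WL algorithm distinguishes the graphs if and only if Spoiler wins with $k+1$ pairs \cite{CFI92,Hel96}. Let $\wl(G_0,G_1)$ be the least such $k$.

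\begin{theorem}\label{thm:wl}
For non-isomorphic colored graphs $G_0,G_1$ on $N$ vertices with color classes of size at most $4$, the quantity $\wl(G_0,G_1)$ is $\PSPACE$-hard to approximate within a factor of $N^{1/50}$.
\end{theorem}
\begin{proof}
We use the standard construction \cite{CFI92,ABD09}. The graph $G_1$ has vertices $(y,0)$ and $(y,1)$ of color $y$ for each variable $y$ of $\Phi$. It has a vertex $(e,\beta)$ of color $e$ for each axiom $e$ and each assignment $\beta$ to the variables of $e$ that satisfies $e$. This vertex is joined to $(y,\beta_y)$ for each variable $y$ of $e$. The graph $G_0$ is built in the same way after setting all right sides to zero. An isomorphism would send each $(y,0)$ to some $(y,\theta_y)$ with $\theta$ satisfying $\Phi$, so the graphs are not isomorphic.

In the completeness case, Spoiler follows a decision tree of depth at most $k$. To query $y$, he places a fresh pebble on $(y,0)$ in $G_0$, and reads the answer from Duplicator's vertex $(y,\theta_y)$. At a leaf, the answers violate some axiom $e$. He then pebbles $(e,0)$ in $G_0$, which is adjacent to the pebbled vertex of every variable of $e$. No vertex of color $e$ in $G_1$ has the corresponding adjacencies. Hence $\wl(G_0,G_1)\le k$.

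In the soundness case, let $3p\le K$. Let $U$ be the set of variables that underlie the colors of the pebbled vertices, so $|U|\le3p$. Duplicator keeps some $\theta\in\Sol(U)$ such that each pebbled vertex of $G_0$ is matched with its translate by $\theta$. Such a matching is a partial isomorphism. When a pair is lifted, she restricts $\theta$ to the variables that remain. For each color, with variable set $V$, she extends $\theta$ to an element of $\Sol(U\cup V)$ by \cref{lem:sol}, and translates the color class by this extension. For the color of an axiom, the extension satisfies that axiom, so the translation maps the class in $G_0$ bijectively onto the class in $G_1$. These maps together form her bijection, and the invariant holds wherever Spoiler places the pair. Hence $\wl(G_0,G_1)\ge\lfloor K/3\rfloor$.
\end{proof}

\begin{thebibliography}{dRGNPRS21}\small
\bibitem[ABD09]{ABD09} A.~Atserias, A.~Bulatov, and A.~Dawar. Affine systems of equations and counting infinitary logic. \emph{Theor. Comput. Sci.}, 2009.
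\bibitem[ABRW02]{ABRW02} M.~Alekhnovich, E.~Ben-Sasson, A.~Razborov, and A.~Wigderson. Space complexity in propositional calculus. \emph{SIAM J. Comput.}, 2002.
\bibitem[ABSS97]{ABSS97} S.~Arora, L.~Babai, J.~Stern, and Z.~Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. \emph{J. Comput. Syst. Sci.}, 1997.
\bibitem[AD08]{AD08} A.~Atserias and V.~Dalmau. A combinatorial characterization of resolution width. \emph{J. Comput. Syst. Sci.}, 2008.
\bibitem[AM20]{AM20} A.~Atserias and M.~M\"uller. Automating resolution is NP-hard. \emph{J. ACM}, 2020.
\bibitem[Ber12]{Ber12} C.~Berkholz. On the complexity of finding narrow proofs. \emph{FOCS}, 2012.
\bibitem[BI10]{BI10} E.~Ben-Sasson and R.~Impagliazzo. Random CNF's are hard for the polynomial calculus. \emph{Comput. Complex.}, 2010.
\bibitem[Bon25]{Bon25} \'E.~Bonnet. Treewidth inapproximability and tight ETH lower bound. \emph{STOC}, 2025.
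\bibitem[CFI92]{CFI92} J.-Y.~Cai, M.~F\"urer, and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 1992.
\bibitem[Cha13]{Cha13} S.~M.~Chan. Just a pebble game. \emph{CCC}, 2013.
\bibitem[CLNV15]{CLNV15} S.~M.~Chan, M.~Lauria, J.~Nordstr\"om, and M.~Vinyals. Hardness of approximation in PSPACE and separation results for pebble games. \emph{FOCS}, 2015.
\bibitem[dRGNPRS21]{dRGNPRS21} S.~F.~de Rezende, M.~G\"o\"os, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and D.~Sokolov. Automating algebraic proof systems is NP-hard. \emph{STOC}, 2021.
\bibitem[ET01]{ET01} J.~L.~Esteban and J.~Tor\'an. Space bounds for resolution. \emph{Inf. Comput.}, 2001.
\bibitem[GKMP09]{GKMP09} P.~Gopalan, P.~G.~Kolaitis, E.~Maneva, and C.~H.~Papadimitriou. The connectivity of Boolean satisfiability: Computational and structural dichotomies. \emph{SIAM J. Comput.}, 2009.
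\bibitem[GKMRW25]{GKMRW25} V.~Guruswami, Karthik C.~S., P.~Manurangsi, X.~Ren, and K.~Wu. On inapproximability of reconfiguration problems: PSPACE-hardness and some tight NP-hardness results. arXiv:2312.17140.
\bibitem[Gri01]{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theor. Comput. Sci.}, 2001.
\bibitem[Gro99]{Gro99} M.~Grohe. Equivalence in finite-variable logics is complete for polynomial time. \emph{Combinatorica}, 1999.
\bibitem[Hel96]{Hel96} L.~Hella. Logical hierarchies in PTIME. \emph{Inf. Comput.}, 1996.
\bibitem[HO24a]{HO24a} S.~Hirahara and N.~Ohsaka. Optimal PSPACE-hardness of approximating set cover reconfiguration. arXiv:2402.12645, 2024.
\bibitem[HO24b]{HO24b} S.~Hirahara and N.~Ohsaka. Probabilistically checkable reconfiguration proofs and inapproximability of reconfiguration problems. \emph{STOC}, 2024.
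\bibitem[HO26]{HO26} S.~Hirahara and N.~Ohsaka. Optimal PSPACE-hardness of approximating $q$-CSP reconfiguration. arXiv:2607.28099, 2026.
\bibitem[HU07]{HU07} A.~Hertel and A.~Urquhart. Game characterizations and the PSPACE-completeness of tree resolution space. \emph{CSL}, 2007.
\bibitem[LRS25]{LRS25} M.~Lichter, S.~Ra{\ss}mann, and P.~Schweitzer. Computational complexity of the Weisfeiler--Leman dimension. \emph{CSL}, 2025.
\bibitem[Nor13]{Nor13} J.~Nordstr\"om. Pebble games, proof complexity, and time-space trade-offs. \emph{Log. Methods Comput. Sci.}, 2013.
\bibitem[Ohs23]{Ohs23} N.~Ohsaka. Gap preserving reductions between reconfiguration problems. \emph{STACS}, 2023.
\bibitem[Ohs24]{Ohs24} N.~Ohsaka. Gap amplification for reconfiguration problems. \emph{SODA}, 2024.
\bibitem[Ope26a]{OAI26a} OpenAI. Unconditional time lower bounds for Weisfeiler--Leman equivalence. Preprint, \texttt{github.com/openai/math}, September 2026.
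\bibitem[Ope26b]{OAI26b} OpenAI. Manuscript on polynomial-factor hardness of the closest vector problem, 2026. Cited from memory for the idea of the encoding; no statement from it is assumed.
\bibitem[PY91]{PY91} C.~H.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.}, 1991.
\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.
\bibitem[Sep24]{Sep24} T.~Seppelt. An algorithmic meta theorem for homomorphism indistinguishability. \emph{MFCS}, 2024.
\bibitem[WAPL14]{WAPL14} Y.~Wu, P.~Austrin, T.~Pitassi, and D.~Liu. Inapproximability of treewidth, one-shot pebbling, and related layout problems. \emph{J. Artif. Intell. Res.}, 2014.
\end{thebibliography}

\end{document}
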